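\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\title{\Large Discrete Load Balancing with Optimal Discrepancy\\ Under Negatively Dependent Rounding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider iterative load balancing with indivisible tokens: in each round, matched nodes average their loads, and a leftover token goes to a random endpoint. We prove that for every sequence of matchings, the gap between the largest and smallest load falls to $2$, with high probability, within a constant multiple of the time needed to balance divisible load. The value $2$ is optimal. The best previous bound for general graphs was $3$, proved within a spectral estimate of that time \cite{BEF26}. We also show that if any $d$ consecutive matchings connect the $n$ nodes, then the discrete process trails the divisible one by only $O(d\log^2 n)$ rounds. Both results extend to averaging in groups of any size, provided the rounding satisfies 1-negative association. The proof applies the exponential-moment comparison of \cite{DLLSV} to the loads seen along the trajectory of a token.
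\end{abstract}

\section{Introduction}

Repeated local averaging is a basic way to spread work over a network. Each of $n$ nodes holds some load. In each round a matching is activated, and matched nodes split their combined load evenly. Progress is measured by the \emph{discrepancy}, the largest load minus the smallest. If load is divisible, this \emph{continuous process} is linear and is well understood through Markov chains. If load consists of indivisible tokens, an odd total leaves one token over, and the \emph{discrete process} gives it to a uniformly random endpoint. How much is lost to this rounding has been studied since the work of Muthukrishnan, Ghosh and Schultz \cite{MGS98} and Rabani, Sinclair and Wanka \cite{RSW98}.

Let $K\ge1$ bound the initial discrepancy. The benchmark is the following time for the continuous process.

\begin{definition}\label{def:smooth}
A sequence of matchings is $\tau$-smoothing if any $\tau$ consecutive rounds of the continuous process shrink the discrepancy of every load vector by a factor of at least $2Kn$.
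\end{definition}

In the standard models, $\tau$ is at most the \emph{spectral bound} $O(\log(Kn)/(1-\lambda))$, where $1-\lambda$ is a spectral gap per round. Sauerwald and Sun \cite{SS12} showed that on regular graphs, random matchings reach a constant discrepancy within the spectral bound. For arbitrary sequences of matchings, they obtained discrepancy $O(\log^{\delta}n)$ in $O(\tau)$ rounds for any fixed $\delta>0$, and $O(\log\log n)$ in $O(\tau\log\log n)$ rounds. Berenbrink et al.\ \cite{BEF26} recently proved discrepancy $3$ within the spectral bound on arbitrary graphs. Discrepancy $1$ cannot be guaranteed in $o(n)$ rounds (Claim~\ref{cl:lower}). To our knowledge, two questions have remained open. Can the discrepancy be brought down to $2$? And does a constant discrepancy follow in $O(\tau)$ rounds for every sequence of matchings? We answer both positively.

\begin{theorem}\label{thm:intro}
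Fix $a\ge1$ and let $n$ be sufficiently large. Consider any fixed sequence of matchings and any initial load of discrepancy at most $K$. With probability at least $1-n^{-a}$, the discrete process has discrepancy at most $2$ from round $T$ onward, where:
\begin{itemize}
\item $T=O(\tau)$, if the sequence is $\tau$-smoothing;
\item $T=s+O(d\log^2 n)$, if any $d$ consecutive matchings form a connected graph on all $n$ nodes and the continuous process has discrepancy at most $1/2$ after round $s$.
\end{itemize}
The implied constants depend only on $a$.
\end{theorem}

The first bound makes no assumption on degrees or eigenvalues. In the second, the cost of rounding is additive and does not depend on $K$ or on how slowly the network mixes. On a cycle, for instance, the continuous process needs $\Omega(n^2)$ rounds in the worst case, and the discrete process follows $O(\log^2n)$ rounds later. Both bounds come from Theorem~\ref{thm:main}, which compares the two processes at all times, including before they are balanced.

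We assume throughout that the matchings are chosen independently of the rounding. We do not treat the diffusion model, in which a node trades with all its neighbors at once, and we do not know whether the factor $\log^2n$ is necessary.

\paragraph{Techniques.}
Duppala, Li, Luque, Srinivasan and Valieva \cite{DLLSV} bound exponential moments of negatively dependent bits by exchanging the bits for independent copies, one at a time. We do this inside each averaging group, and then remove the rounds one at a time, from last to first. This gives a sub-Gaussian bound for any fixed linear form in the rounding errors. Applied to the load of one node, it yields only discrepancy $O(\sqrt{\log n})$, so we apply it to a different linear form.

Suppose a node has load above an integer $\ell$ at the end. Then some trajectory through the network meets only loads of at least $\ell$. We weight the loads along this trajectory so that the total weight is its \emph{capacity}: the expected number of random walks, one started at each node, that run into it. The weighted load is a continuous term plus a linear form in the rounding errors, whose variance proxy is at most the capacity. So if $\ell$ exceeds every continuous load by $\epsilon$, a fixed trajectory is this heavily loaded with probability at most $\exp(-\epsilon^2\capa/2)$. We then show that $O(\tau)$ rounds force every trajectory to have capacity $C\log n$, for any desired constant $C$.

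There are too many trajectories for a union bound. We instead divide the final surplus among them, so that the expected share of a trajectory is controlled by its probability under the random walk. This share depends on the rounding, but in each round only on the rounding in the group that the trajectory visits. Our linear form has constant coefficients on that group, so those errors cancel and the exponential-moment bound survives.

\paragraph{Applications.}
Theorem~\ref{thm:main} gives discrepancy $2$ within the spectral bound for periodic sequences (balancing circuits), for random matchings, and for the asynchronous model with one random edge per round. It gives perfect balance when the average load is bounded away from the integers. It also allows groups of any size to average at once, with leftover tokens placed by any 1-negatively associated rule that treats the nodes of a group equally in expectation. Section~\ref{sec:apps} has the details.

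\paragraph{Related Work.}
Writing the difference between the two processes as a weighted sum of rounding errors goes back to \cite{RSW98}. Friedrich and Sauerwald \cite{FS09} analyzed randomized rounding in this way. The telescoping of squared norms in Lemma~\ref{lem:fixed} is from \cite{SS12}, which also introduced the view of tokens as negatively correlated random walks. The closest work is \cite{BEF26}, which follows individual tokens whose heights never increase. Our division of the surplus is an unlabelled version of that idea. Discrepancy $2$ was known for the complete graph \cite{BFKK19} and for a specially constructed network \cite{MS09}.

The expected number of walks that hit a given path is a standard quantity in the study of moving traps \cite{DGRS12}. The energy estimate in the Appendix is due to Nedi\'c, Olshevsky, Ozdaglar and Tsitsiklis \cite{NOOT09}. We need the comparison of \cite{DLLSV} only for linear exponents, where the resulting inequality goes back to Panconesi and Srinivasan \cite{PS97}.

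\section{Preliminaries}

\subsection{Negative Dependence}

\paragraph{1-Negative Association.}
Binary random variables $Y_1,\ldots,Y_b$ are 1-negatively associated \cite{DLLSV} if
\[
\E[Y_i\,g]\le\E[Y_i]\,\E[g]
\]
for every $i$ and every non-decreasing function $g$ of $(Y_j)_{j\ne i}$. For binary variables this is the weak negative regression of Qiu and Singla \cite{QS22}. The property passes to subcollections and to $1-Y_1,\ldots,1-Y_b$.

\paragraph{Uniform Subsets.}
The indicators of a uniformly random $r$-element subset of a finite set are negatively associated \cite{JP83}, and in particular 1-negatively associated.

\subsection{Load-Balancing Processes}

Let $V$ be a set of $n\ge3$ nodes. We write $\|\cdot\|$ for the Euclidean norm on $\R^V$, $\disc(x)=\max x-\min x$, and $(s,T]$ for the interval of rounds $s+1,\ldots,T$.

\paragraph{Schedules.}
A schedule is a fixed sequence of partitions of $V$ into \emph{blocks}, one for each round $t\ge1$. Matchings are the case in which all blocks have size one or two. Let $M_t$ be the matrix that replaces each coordinate by the average over its block in round $t$. It is doubly stochastic and is an orthogonal projection, so
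\begin{equation}\label{eq:pyth}
\|c-M_tc\|^2=\|c\|^2-\|M_tc\|^2\qquad\text{for all }c\in\R^V.
\end{equation}

\paragraph{Continuous Process.}
Given an initial load $x_0\in\mathbb{Z}^V$, set $z_0=x_0$ and $z_t=M_tz_{t-1}$.

\paragraph{Discrete Process.}
Let $\F_t$ be the history up to the end of round $t$. For a block $B$ of round $t$, write the average of $x_{t-1}$ over $B$ as $q+p$, with $q\in\mathbb{Z}$ and $0\le p<1$. Each $v\in B$ receives $x_t(v)=q+Y_v$. Given $\F_{t-1}$, the binary variables $(Y_v)_{v\in B}$ are 1-negatively associated, each has mean $p$, and their sum is $p|B|$. Different blocks are rounded independently given $\F_{t-1}$. The \emph{rounding error}
\[
\xi_t=x_t-M_tx_{t-1}
\]
sums to zero on each block. For matchings this is exactly the process of the introduction.

Three facts are immediate. The largest load never increases and the smallest never decreases. We have $\E[x_t]=z_t$. Finally, $-x_t$ is again a discrete process for the same schedule.

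\paragraph{Mixing and Connected Intervals.}
An interval $(s,T]$ is \emph{mixing} if every entry of $M_T\cdots M_{s+1}$ lies in $[\frac1{2n},\frac3{2n}]$. It is \emph{connected} if for every nonempty $S\subsetneq V$, some block of one of its rounds meets both $S$ and $V\setminus S$.

\section{Discrepancy Bounds}

\subsection{Exponential Moments of the Rounding Errors}

We start with a single block. The first step of the proof is the replacement argument of \cite{DLLSV}.

\begin{lemma}\label{lem:block}
Let $(Y_v)_{v\in B}$ be 1-negatively associated binary variables with common mean $p$ and constant sum. For every $c\in\R^B$ with average $\bar c$,
\[
\E\Big[\exp\Big(\sum_{v\in B}c_v(Y_v-p)\Big)\Big]\le\exp\Big(\frac14\sum_{v\in B}(c_v-\bar c)^2\Big).
\]
\end{lemma}
\begin{proof}
First let $b\in\R^B$ have all entries non-negative or all entries non-positive. Fix $v$ and put $G=\exp(\sum_{u\ne v}b_uY_u)$. Then
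\[
e^{\ip bY}=G+Y_v\,(e^{b_v}-1)\,G.
\]
In both cases $(e^{b_v}-1)G$ is a non-decreasing function of $(Y_u)_{u\ne v}$. By 1-negative association, exchanging $Y_v$ for an independent copy cannot decrease the expectation. That is, $\E[e^{\ip bY}]\le\E[e^{b_vY_v}]\,\E[G]$. We repeat this for the remaining variables and apply Hoeffding's lemma to each factor, which gives
\begin{equation}\label{eq:onesign}
\E\Big[\exp\Big(\sum_vb_v(Y_v-p)\Big)\Big]\le\exp(\|b\|^2/8).
\end{equation}

Since $\sum_v(Y_v-p)=0$, we may assume that $\bar c=0$. Split $c=c^+-c^-$ into its positive and negative parts. By Cauchy--Schwarz and \eqref{eq:onesign} for $b=2c^+$ and $b=-2c^-$, the expectation in the lemma is at most $\exp(\|c^+\|^2/4+\|c^-\|^2/4)=\exp(\|c\|^2/4)$.
\end{proof}

The next lemma treats a whole round. It allows an extra factor that depends on one block, provided the coefficients are constant there.

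\begin{lemma}\label{lem:round}
Let $c\in\R^V$ be deterministic. Then
\[
\E\big[e^{\ip c{\xi_t}}\mid\F_{t-1}\big]\le\exp\big(\|c-M_tc\|^2/4\big).
\]
Moreover, suppose $c$ is constant on a block $B$ of round $t$, and $R\ge0$ depends only on $\F_{t-1}$ and the rounding in $B$. Then
\[
\E\big[R\,e^{\ip c{\xi_t}}\mid\F_{t-1}\big]\le\E[R\mid\F_{t-1}]\,\exp\big(\|c-M_tc\|^2/4\big).
\]
\end{lemma}
\begin{proof}
For the first bound, multiply Lemma~\ref{lem:block} over the blocks. For the second, $B$ contributes zero to $\ip c{\xi_t}$ because $\xi_t$ sums to zero on $B$. Hence $R$ and $\ip c{\xi_t}$ are independent given $\F_{t-1}$.
\end{proof}

\begin{lemma}\label{lem:fixed}
For every $t\ge0$ and $c\in\R^V$, we have $\E[e^{\ip c{x_t-z_t}}]\le\exp(\|c\|^2/4)$.
\end{lemma}
\begin{proof}
The case $t=0$ is trivial. For $t\ge1$ we have $\ip c{x_t-z_t}=\ip{M_tc}{x_{t-1}-z_{t-1}}+\ip c{\xi_t}$. Lemma~\ref{lem:round} and induction bound the expectation by $\exp(\|c-M_tc\|^2/4+\|M_tc\|^2/4)$. Now use \eqref{eq:pyth}.
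\end{proof}

\subsection{Trajectories and Their Capacity}

Nothing in this subsection depends on the law of the rounding. The \emph{random walk} of the schedule moves in round $t$ from $X_{t-1}$ to a uniformly random node $X_t$ of the same block.

\begin{definition}
A trajectory on $(s,T]$ is a sequence $w=(w_s,\ldots,w_T)$ of nodes such that, for each $t\in(s,T]$, the nodes $w_{t-1}$ and $w_t$ lie in the same block $B_t$ of round $t$. The walk meets $w$ in round $t$ if $X_{t-1}\in B_t$, or equivalently $X_t\in B_t$. For $s\le t\le T$, let
\[
g_t(v)=\Pr[\text{the walk meets $w$ in some round of }(t,T]\mid X_t=v].
\]
The capacity of $w$ is $\capa(w)=\sum_{v\in V}g_s(v)$.
\end{definition}

Let $\pi(w)=\prod_{t\in(s,T]}|B_t|^{-1}$ be the probability that the walk started at $w_s$ follows $w$. Summing over all trajectories on $(s,T]$ gives $\sum_w\pi(w)=n$.

For $t\in(s,T]$, let $h_t$ equal $1$ on $B_t$ and $g_t$ elsewhere, and put $e_t=h_t-g_t$. The vectors $e_t$ are the weights we will place on the loads along $w$. Each is non-negative and vanishes outside $B_t$. By the Markov property,
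\begin{equation}\label{eq:rec}
g_T=0,\qquad g_{t-1}=M_th_t=M_t(g_t+e_t).
\end{equation}

\begin{claim}\label{cl:ids}
With all sums over $t\in(s,T]$, we have
\begin{align}
\capa(w)&=\sum_t\|e_t\|_1,\label{eq:mass}\\
\|g_s\|^2+\sum_t\|h_t-M_th_t\|^2&\le2\capa(w),\label{eq:energy}\\
\sum_t\ip{e_t}{x_t}&=\ip{g_s}{x_s}+\sum_t\ip{h_t}{\xi_t}.\label{eq:dual}
\end{align}
In addition, $\|h_t\|_1\le\capa(w)$ for each $t$.
\end{claim}
\begin{proof}
Since $M_t$ preserves sums, \eqref{eq:rec} gives $\|g_{t-1}\|_1=\|h_t\|_1=\|g_t\|_1+\|e_t\|_1$. This proves \eqref{eq:mass} and the last statement.

All entries of $g_t$ and $h_t$ lie in $[0,1]$, so
\begin{equation}\label{eq:raise}
\|h_t\|^2-\|g_t\|^2=\ip{e_t}{h_t+g_t}\le2\|e_t\|_1.
\end{equation}
By \eqref{eq:pyth} and \eqref{eq:rec}, the left side of \eqref{eq:energy} equals $\|g_s\|^2+\sum_t(\|h_t\|^2-\|g_{t-1}\|^2)=\sum_t(\|h_t\|^2-\|g_t\|^2)$. So \eqref{eq:energy} follows from \eqref{eq:raise} and \eqref{eq:mass}.

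Finally, $\ip{g_t+e_t}{x_t}=\ip{h_t}{M_tx_{t-1}+\xi_t}=\ip{g_{t-1}}{x_{t-1}}+\ip{h_t}{\xi_t}$. Summing over $t$ gives \eqref{eq:dual}.
\end{proof}

We now bound the capacity from below. If the capacity is small, then a walk that leaves the trajectory is likely to come back to it. This cannot happen on a mixing interval.

\begin{lemma}\label{lem:return}
Every trajectory $w$ on $(s,T]$ satisfies $\Pr[X_T=w_T\mid X_s=w_s]\ge e^{-\capa(w)}$.
\end{lemma}
\begin{proof}
Write $E_t=\|e_t\|_1$. For $v\in B_t$, let $\alpha_t=\Pr[X_T=w_T\mid X_{t-1}=v]$. This does not depend on the choice of $v\in B_t$. We show by downward induction that $\alpha_t\ge\exp(-\sum_{t'\ge t}E_{t'})$. The case $t=s+1$ is the lemma, by \eqref{eq:mass}.

For $t=T$ we have $\alpha_T=1/|B_T|$ and $E_T=|B_T|$, so the bound holds. Let $t<T$. Since $w_t\in B_{t+1}$, we have $g_t(w_t)=1$, so $e_t(w_t)=0$ and $|B_t|\ge E_t+1$. A walk that is in $B_t$ at time $t-1$ is uniform on $B_t$ at time $t$. It therefore meets $w$ again in a later round with probability
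\[
\frac1{|B_t|}\sum_{v\in B_t}g_t(v)=1-\frac{E_t}{|B_t|}\ge\frac1{1+E_t}\ge e^{-E_t}.
\]
If the first such round is $t'$, apply the Markov property at time $t'-1$. This gives $\alpha_t\ge e^{-E_t}\min_{t'>t}\alpha_{t'}$ and completes the induction.
\end{proof}

\begin{lemma}\label{lem:mixing}
If $(s,T]$ contains $2L$ disjoint mixing intervals, then every trajectory on $(s,T]$ has capacity at least $\min\{n/2,\,(L\ln n)/8\}$.
\end{lemma}
\begin{proof}
List the intervals in order as $I_1,\ldots,I_{2L}$. By Lemma~\ref{lem:return}, the restriction of $w$ to any one of them has capacity at least $\ln(2n/3)\ge\frac12\ln n$.

Condition on the walk up to the start of $I_{2j-1}$. At the end of $I_{2j-1}$, it is at each node with probability at least $1/(2n)$. Doubly stochastic steps preserve this bound, so it also holds at the start of $I_{2j}$. Hence the walk meets $w$ during $I_{2j}$ with conditional probability at least $(\ln n)/(4n)$. From any starting node, it thus meets $w$ with probability at least $1-\exp(-L\ln n/(4n))$. Sum over the starting nodes and use $1-e^{-y}\ge\frac12\min\{1,y\}$.
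\end{proof}

\begin{lemma}\label{lem:connected}
If $(s,T]$ contains $L$ disjoint connected intervals, then every trajectory on $(s,T]$ has capacity at least $\min\{n/2,\sqrt{L/32}\}$.
\end{lemma}
\begin{proof}
Let $\kappa=\capa(w)$, so $\kappa\ge1$, and suppose that $\kappa<n/2$. Take one of the connected intervals, say $(s',t']$. The largest entry of $h_{t'}$ is $1$ and its entries sum to at most $\kappa$. For $j=\lceil2\kappa\rceil\le n$, its $j$th largest entry is therefore at most $1/2$. So the first $j-1\le2\kappa$ gaps between its sorted entries add up to at least $1/2$, and their squares add up to at least $1/(8\kappa)$. By Lemma~\ref{lem:gaps} in the Appendix, the vector $f=M_{s'+1}\cdots M_{t'}h_{t'}$ satisfies
\[
\|f\|^2\le\|h_{t'}\|^2-\frac1{16\kappa}.
\]
Unrolling \eqref{eq:rec} gives $g_{s'}=f+r$, where $r\ge0$ and $\|r\|_1=\sum_{s'<t<t'}\|e_t\|_1$. As $0\le f\le g_{s'}\le1$, we have $\|g_{s'}\|^2\le\|f\|^2+2\|r\|_1$. Together with \eqref{eq:raise}, this yields
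\[
\|g_{s'}\|^2\le\|g_{t'}\|^2+2\sum_{t\in(s',t']}\|e_t\|_1-\frac1{16\kappa}.
\]
For a round $t$ outside the $L$ intervals, \eqref{eq:rec} and \eqref{eq:raise} give $\|g_{t-1}\|^2\le\|g_t\|^2+2\|e_t\|_1$. Adding all these inequalities, we obtain $0\le\|g_s\|^2\le2\kappa-L/(16\kappa)$, that is, $\kappa^2\ge L/32$.
\end{proof}

\subsection{Proof of the Discrepancy Bound}

The following lemma is the core of the argument. It bounds the expected number of tokens that sit above the continuous maximum by more than a small margin.

\begin{lemma}\label{lem:surplus}
Let $0\le s<T$ and $0<\epsilon\le1$, and put $\ell=\lceil\max z_s+\epsilon\rceil$. Then
\[
\E\Big[\sum_{v\in V}(x_T(v)-\ell)^+\Big]\le\sum_w\pi(w)\exp\big(-\epsilon^2\capa(w)/2\big),
\]
where $w$ ranges over all trajectories on $(s,T]$.
\end{lemma}
\begin{proof}
Call $u_t(v)=(x_t(v)-\ell)^+$ the surplus of $v$ at time $t$. Let $B$ be a block of round $t$ on which $x_{t-1}$ has average $q+p$. The function $y\mapsto(y-\ell)^+$ is convex, and it is affine on $[q,q+1]$ because $\ell$ is an integer. So for $v\in B$,
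\begin{equation}\label{eq:jensen}
\E[u_t(v)\mid\F_{t-1}]=(q+p-\ell)^+\le\frac1{|B|}\sum_{v'\in B}u_{t-1}(v').
\end{equation}
In particular, a block with no surplus before the round has none after it.

We divide the surplus among trajectories. With the convention $0/0=0$, define
\[
\rho_t(w)=\frac{u_t(w_t)}{\sum_{v\in B_t}u_{t-1}(v)},\qquad
\mu(w)=u_s(w_s)\prod_{t\in(s,T]}\rho_t(w).
\]
The sum of $\mu(w)$ over trajectories ending at $v$ is $u_T(v)$. This follows by induction on $T$: summing over $w_{T-1}\in B_T$ cancels the denominator of $\rho_T$. It is therefore enough to show, for each fixed $w$, that
\begin{equation}\label{eq:goal}
\E[\mu(w)]\le\pi(w)\exp\big(-\epsilon^2\capa(w)/2\big).
\end{equation}

Fix $w$. The vectors $g_t,h_t,e_t$ are then deterministic. Put
\[
D=\ip{g_s}{x_s-z_s}+\sum_{t\in(s,T]}\ip{h_t}{\xi_t}.
\]
Suppose that $\mu(w)>0$. Then $x_t(w_t)\ge\ell+1$ for every $t\in(s,T]$. Loads in a block differ by at most one after averaging, so $x_t\ge\ell$ on all of $B_t$. By \eqref{eq:dual} and \eqref{eq:mass},
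\[
D=\sum_t\ip{e_t}{x_t}-\ip{g_s}{z_s}\ge(\ell-\max z_s)\capa(w)\ge\epsilon\capa(w).
\]
It follows that
\begin{equation}\label{eq:tilt}
\E[\mu(w)]\le e^{-\epsilon^2\capa(w)}\,\E\big[\mu(w)\,e^{\epsilon D}\big].
\end{equation}

We bound the last expectation by removing the rounds $T,T-1,\ldots,s+1$ in turn. The factor $\rho_t(w)$ depends only on $\F_{t-1}$ and the rounding in $B_t$, and $h_t$ is constant on $B_t$. So Lemma~\ref{lem:round} and \eqref{eq:jensen} give
\[
\E\big[\rho_t(w)\,e^{\epsilon\ip{h_t}{\xi_t}}\mid\F_{t-1}\big]\le\frac1{|B_t|}\exp\Big(\frac{\epsilon^2}4\|h_t-M_th_t\|^2\Big).
\]
The right side is deterministic. After all these rounds are removed, what remains is the expectation of $u_s(w_s)e^{\epsilon\ip{g_s}{x_s-z_s}}$. Since $\ell\ge z_s(w_s)$ and $y^+\le e^{y-1}$, we have $u_s(w_s)\le\exp(x_s(w_s)-z_s(w_s)-1)$. Let $\delta$ be the indicator vector of $w_s$. Lemma~\ref{lem:fixed} gives
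\[
\E\big[u_s(w_s)\,e^{\epsilon\ip{g_s}{x_s-z_s}}\big]
\le\exp\Big(\frac14\|\epsilon g_s+\delta\|^2-1\Big)
\le\exp\Big(\frac{\epsilon^2}4\|g_s\|^2\Big),
\]
where we used $(2\epsilon g_s(w_s)+1)/4\le1$. Multiplying these bounds and applying \eqref{eq:energy}, we get
\[
\E\big[\mu(w)\,e^{\epsilon D}\big]\le\pi(w)\exp\big(\epsilon^2\capa(w)/2\big).
\]
With \eqref{eq:tilt}, this proves \eqref{eq:goal}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $a\ge1$ and $0<\epsilon\le1$. Put $\gamma=(a+2)/\epsilon^2$ and assume that $n\ge4\gamma\ln n$. Suppose that $(s,T]$ contains at least $34\gamma$ disjoint mixing intervals, or at least $128\gamma^2\ln^2n$ disjoint connected intervals. Then for every initial load, with probability at least $1-n^{-a}$,
\[
\lfloor\min z_s-\epsilon\rfloor\le x_t(v)\le\lceil\max z_s+\epsilon\rceil\qquad\text{for all }v\in V\text{ and }t\ge T.
\]
\end{theorem}
\begin{proof}
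In the first case, apply Lemma~\ref{lem:mixing} with $L=\lfloor17\gamma\rfloor\ge16\gamma$. In the second, apply Lemma~\ref{lem:connected}. Either way, every trajectory on $(s,T]$ has capacity at least $2\gamma\ln n$. Since $\sum_w\pi(w)=n$, Lemma~\ref{lem:surplus} bounds the expected total surplus at time $T$ by
\[
n\exp(-\epsilon^2\gamma\ln n)=n^{-a-1}.
\]
The total surplus is a non-negative integer, so the upper bound on $x_T$ fails with probability at most $n^{-a-1}$. The same argument for $-x_t$ gives the lower bound. Both bounds persist after round $T$, because the range of the loads never grows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Take $\epsilon=1/4$. If $\disc(z_s)\le1/2$, then $[\min z_s-\epsilon,\max z_s+\epsilon]$ has length at most $1$. The two integer bounds in Theorem~\ref{thm:main} then differ by at most $2$.

Suppose the sequence is $\tau$-smoothing. Then $\disc(z_\tau)\le1/2$. Each column of a product of $\tau$ consecutive matrices $M_t$ has average $1/n$ and discrepancy at most $1/(2n)$, so every interval of $\tau$ rounds is mixing. Take $s=\tau$ and $T=(1+\lceil34\gamma\rceil)\tau$.

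For the second statement, every interval of $d$ rounds is connected. Take $T=s+d\lceil128\gamma^2\ln^2n\rceil$.
\end{proof}

\subsection{Standard Schedules and Optimality}\label{sec:apps}

In this subsection $a$ is fixed and $n$ is sufficiently large. ``With high probability'' means with probability at least $1-n^{-a}$. A random schedule is independent of the rounding, and we apply Theorem~\ref{thm:main} after conditioning on it.

\begin{corollary}\label{cor:spectral}
Let $\disc(x_0)\le K$. With high probability, the discrete process has discrepancy at most $2$ after
\begin{enumerate}
\item $O(d\log(Kn)/(1-\sigma))$ rounds, if the schedule has period $d$ and $\sigma<1$ is the operator norm of $M_d\cdots M_1$ on vectors with sum zero;
\item $O(\log(Kn)/(1-\lambda))$ rounds, if the rounds are independent and identically distributed and $\lambda<1$ is the largest eigenvalue of $\E[M_1]$ on vectors with sum zero.
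\end{enumerate}
\end{corollary}
\begin{proof}
Let $J$ be the matrix with all entries $1/n$, and let $N$ be the product of the matrices of an interval. Call the interval good if $\|N-J\|_F\le1/(4Kn)$, in the Frobenius norm. A good interval is mixing. If the interval $(0,s]$ is good, then $\disc(z_s)\le2K\sqrt n/(4Kn)\le1/2$. As in the proof of Theorem~\ref{thm:intro}, it suffices for the schedule to begin with a sufficiently large constant number of good intervals.

In the periodic case, $j$ full periods give $\|N-J\|_F\le\sqrt n\,\sigma^j$, and the first bound follows.

In the random case, $M_t$ is a projection, so $\E\|M_ty\|^2=\ip y{\E[M_1]y}\le\lambda\|y\|^2$ for every $y$ with sum zero. An interval of $j$ rounds thus has $\E\|N-J\|_F^2\le n\lambda^j$. For $j=\lceil(1-\lambda)^{-1}\ln(16K^2n^{a+5})\rceil$, Markov's inequality shows that it is good with probability at least $1-n^{-a-2}$. Take a union bound over the intervals, and use Theorem~\ref{thm:main} with $a+1$ in place of $a$.
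\end{proof}

The additive bound also holds for random matchings.

\begin{corollary}
Suppose the rounds are independent matchings of a connected graph, and each edge is used in each round with probability at least $p$. Let $s$ be the first round with $\disc(z_s)\le1/2$. With high probability, the discrete process has discrepancy at most $2$ after $s+O(p^{-1}\log^3n)$ rounds.
\end{corollary}
\begin{proof}
Fix a spanning tree. An interval of $\lceil(a+4)p^{-1}\ln n\rceil$ rounds uses all of its edges, and is therefore connected, with probability at least $1-n^{-a-3}$. Since $s$ is a stopping time for the schedule, this applies to each of the $O(\log^2n)$ consecutive intervals of that length following $s$. Take a union bound, and use Theorem~\ref{thm:main} with $a+1$ and $\epsilon=1/4$.
\end{proof}

Discrepancy $2$ is needed only when the average load $\bar x$ is close to an integer. The next statement is immediate from Theorem~\ref{thm:main}.

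\begin{corollary}
In the setting of Theorem~\ref{thm:main}, suppose that $\bar x$ is at distance at least $2\epsilon$ from every integer, and that all entries of $z_s$ are within $\epsilon$ of $\bar x$. Then with probability at least $1-n^{-a}$, every load equals $\lfloor\bar x\rfloor$ or $\lceil\bar x\rceil$ from round $T$ onward.
\end{corollary}

We close with the two lower bounds. First, rounding cannot speed up the process: $\E[x_t]=z_t$ and convexity give $\E[\disc(x_t)]\ge\disc(z_t)$. Second, the value $2$ cannot be improved whenever $\tau=o(n)$, as on hypercubes and expanders. This obstruction is known (see \cite{SS12,BEF26}), and we include its short proof.

\begin{claim}\label{cl:lower}
For every sequence of matchings and every $T$, there is an initial load of discrepancy $2$ for which $\Pr[\disc(x_T)\le1]\le T/(n-1)$.
\end{claim}
\begin{proof}
Choose a uniformly random ordered pair of distinct nodes and give them loads $2$ and $0$. Give every other node load $1$. The discrepancy stays $2$ until the loads $2$ and $0$ are matched to each other. Until then, the process agrees in law with the one that swaps the contents of each matched pair with probability $1/2$. In that process the two special positions always form a uniformly random ordered pair, so they are matched in a given round with probability at most $1/(n-1)$. A union bound over the rounds proves the estimate on average over the initial pair, and hence for some pair.
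\end{proof}

\appendix
\section{Averaging over a Connected Interval}

The following estimate is a version of one in \cite{NOOT09}. We give the proof for blocks of arbitrary size.

\begin{lemma}\label{lem:gaps}
Let $y\in\R^V$ have sorted entries $y^{(1)}\ge\cdots\ge y^{(n)}$. Applying the matrices of a connected interval to $y$, in any order, decreases its squared norm by at least $\frac12\sum_{i<n}(y^{(i)}-y^{(i+1)})^2$.
\end{lemma}
\begin{proof}
Order the nodes by their entries in $y$, and let $S_i$ consist of the first $i$ of them. For each $i<n$, consider the first matrix applied that has a block meeting both $S_i$ and $V\setminus S_i$. Assign $i$ to one such block of that matrix.

Until that matrix is applied, all values in $S_i$ are at least $y^{(i)}$ and all other values are at most $y^{(i+1)}$. So, just before the block is averaged, the interval between its smallest and largest values contains $[y^{(i+1)},y^{(i)}]$. These intervals have disjoint interiors for different $i$. Hence the difference $R$ between the largest and smallest values in a block is at least the sum of the gaps assigned to it.

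Averaging a block decreases the squared norm by the sum of squared deviations from the block's mean. This is at least $R^2/2$, and so at least half the sum of the squares of the assigned gaps. Summing over all blocks of all the matrices proves the lemma.
\end{proof}

\end{document}
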